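\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\calf}{\mathcal F}
\newcommand{\calg}{\mathcal G}
\newcommand{\calp}{\mathcal P}
\newcommand{\uE}{\underline{E}}
\newcommand{\Kr}{\widetilde K_0}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Lk}{\operatorname{Lk}}
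\newcommand{\inj}{\operatorname{inj}}
\newcommand{\id}{\operatorname{id}}

\title[Finiteness obstructions and Euler characteristics of groups]
{Realization of finiteness obstructions and uniqueness of Euler characteristics for groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Serre asked whether every group of type (FP) admits a finite free resolution, that is,
whether one particular element of its reduced projective class group vanishes. We prove
that every element of the projective class group of a group of type (FP) is the finiteness
obstruction of a larger group which retracts onto it. Hence a positive answer to Serre's
question is equivalent to the $K$-theoretic Farrell--Jones Conjecture in degrees at most zero
for the integral group rings of all groups of type (FP). The same holds within finitely
presented groups, where the question is whether finitely dominated aspherical complexes are
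homotopy finite. Our construction also shows that the formula for HNN extensions alone
characterizes the Euler characteristic of groups of type (F) up to normalization. More
generally, we classify all invariants obeying this formula on groups with a finite
classifying space for proper actions.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction and Statement of Results}

Fiore, L\"uck, and Sauer \cite{FLS1} derive the Euler characteristics of a category from
a single class in $K$-theory, its finiteness obstruction. Their Homotopy Colimit
Formula \cite[Theorem~4.1]{FLS2} computes these invariants for a category assembled from
simpler ones. Two questions remain already for groups. Which values can the finiteness
obstruction take? And which other invariants obey such a formula? We treat both with one
construction.

The first question goes back to Serre \cite{Serre}, see also
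Brown \cite[Section~VIII.6]{Brown}. A group $G$ is of type (FP) if the trivial
$\IZ G$-module $\IZ$ has a finite resolution $P_*$ by finitely generated projective modules. Its
finiteness obstruction is $o(G)=\sum_n(-1)^n[P_n]\in K_0(\IZ G)$. The modules can be chosen
free, that is, $G$ is of type (FF), precisely when $o(G)$ vanishes in the reduced group
$\Kr(\IZ G)$. Serre's question is whether this always happens. The standard reason for
expecting a positive answer is a statement which appears to be much stronger: the
Farrell--Jones Conjecture predicts that all of $\Kr(\IZ G)$ is zero, see
Bartels--L\"uck--Reich \cite{BLR}. One might hope to avoid it, since the trivial module is a
very special module. Our Realization Theorem, Theorem~\ref{the:realization}, shows that this
is impossible. For every group $\pi$ of type (FP) and \emph{every} $x\in K_0(\IZ\pi)$, it
provides a group $G$ of type (FP) and a split injection $i\colon\pi\to G$ with
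\begin{equation}\label{equ:intro}
o(G)=i_*(x).
\end{equation}
Moreover $\cd(G)\le\max\{\cd(\pi),3\}$, and $G$ is finitely presented if $\pi$ is.
Theorem~\ref{the:Serre} draws the following conclusions.
\begin{itemize}
\item All groups of type (FP) are of type (FF) if and only if $\Kr(\IZ\pi)$ and all negative
$K$-groups of $\IZ\pi$ vanish for all groups $\pi$ of type (FP).
\item All finitely dominated aspherical complexes are homotopy finite if and only if these
$K$-groups vanish for all groups $\pi$ with a finite model for $B\pi$.
\end{itemize}
We prove these equivalences; we do not decide whether the equivalent statements are true.

The idea comes from Mather's observation \cite{Mather} that $X\times S^1$ is homotopy finite
if $X$ is finitely dominated. Finite complexes can be fed into constructions of
aspherical spaces, but the passage to $X\times S^1$ destroys the obstruction of $X$. We
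recover it by passing to an infinite cyclic covering afterwards. The covering is chosen so that it
unwraps $X\times S^1$ to $X\times\IR$, while the rest of the space stays homotopy finite. For
$\pi=\pi_1(X)$ the result is a homotopy pushout
\[
BG\simeq\operatorname{hocolim}\bigl(B\pi\longleftarrow X\longrightarrow F\bigr)
\]
with $F$ a finite complex, from which $o(G)$ can be read off.

The second question has a complete answer. The simplest instance of the Homotopy
Colimit Formula for groups is the formula
\begin{equation}\label{equ:HNN}
\mu(B\ast_C)=\mu(B)-\mu(C)
\end{equation}
for an HNN extension with base group $B$ and associated subgroup $C$. Many groups,
for instance all torsion-free lattices in $SL_3(\IR)$, admit no splitting, so one would expect
\eqref{equ:HNN} to leave much freedom. It leaves none. By the Uniqueness Theorem,
Theorem~\ref{the:uniqueness}, every invariant $\mu$ of groups with a finite model for $BG$ which
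satisfies \eqref{equ:HNN} is given by $\mu(G)=\chi(BG)\cdot\mu(1)$. On groups with a finite
model for the classifying space for proper actions $\uE G$, every such invariant is given by
\[
\mu(G)=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}\mu(G_\lambda),
\]
where $\Lambda_n$ indexes the equivariant cells $G/G_\lambda\times D^n$ of the model. Thus the
formula for one loop of groups forces the formula for complexes of groups of every dimension.

Section~\ref{sec:review} collects what we need about finiteness obstructions and Euler
characteristics. The groups are constructed in Section~\ref{sec:construction}, and their
finiteness obstructions are computed in Section~\ref{sec:formula}. We prove the Realization
Theorem and apply it to Serre's question in Section~\ref{sec:realization}.
Section~\ref{sec:comparison} describes the earlier work on which the construction rests,
above all that of Bestvina--Brady and Leary. The Uniqueness Theorem and its consequences are
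proved in Section~\ref{sec:uniqueness}.

\section{Finiteness Obstructions and Euler Characteristics of Groups}\label{sec:review}

The material in this section is standard. Chain complexes are concentrated in non-negative
degrees, and a module is regarded as a complex concentrated in degree zero. A $G$-$CW$-complex is
\emph{finite} if it has finitely many orbits of cells. We write $G/G_\lambda\times D^n$,
$\lambda\in\Lambda_n$, for its equivariant $n$-cells and $i_\lambda\colon G_\lambda\to G$ for
the inclusions.

\begin{definition}[Finiteness obstruction]
A $\IZ G$-chain complex $C_*$ is \emph{of type (FP)} if it receives a quasi-isomorphism from a
bounded complex $P_*$ of finitely generated projective modules. It has \emph{length at most
$d$} if we can choose $P_n=0$ for $n>d$. Its \emph{finiteness obstruction} is
\[
o(C_*):=\sum_{n\ge0}(-1)^n\cdot[P_n]\in K_0(\IZ G).
\]
The group $G$ is of type (FP) if the trivial module $\IZ$ is, and then $o(G):=o(\IZ)$. The
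least length of $\IZ$ is the cohomological dimension $\cd(G)$.
\end{definition}

These notions depend only on the quasi-isomorphism type. If
$0\to C_*'\to C_*\to C_*''\to0$ is exact and the outer terms are of type (FP) and of length at
most $d$, then so is $C_*$, and
\begin{equation}\label{equ:additivity}
o(C_*)=o(C_*')+o(C_*'').
\end{equation}
See L\"uck \cite[Chapter~11]{Lueck89}. Induction along an inclusion of groups $i$ is exact. So it
preserves type (FP) and bounds on the length, and it acts on obstructions by $i_*$.

Let $\Kr(\IZ G)$ be the quotient of $K_0(\IZ G)$ by the subgroup generated by $[\IZ G]$. A group of
type (FP) is of type (FF), called (FL) by Serre, if and only if $o(G)$ vanishes in $\Kr(\IZ G)$. A
group is \emph{of type (F)} if $BG$ has a finite model. By the work of Wall \cite{Wall65}, $BG$ is
finitely dominated if and only if $G$ is finitely presented and of type (FP), and $G$ is of
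type (F) if and only if it is finitely presented and of type (FF). See
\cite[Sections~VIII.6 and~VIII.7]{Brown}.

The next two lemmas are the forms of the Homotopy Colimit Formula that we use.

\begin{lemma}[Cellular formula for the finiteness obstruction]\label{lem:cellular}
Let $Y$ be a finite $G$-$CW$-complex whose isotropy groups are of type (FP). Then $C_*(Y)$ is of
type (FP), its length is at most $\max\{n+\cd(G_\lambda)\mid n\ge0,\ \lambda\in\Lambda_n\}$, and
\[
o(C_*(Y))=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}(i_\lambda)_*o(G_\lambda).
\]
\end{lemma}
\begin{proof}
We have $C_n(Y)=\bigoplus_{\lambda\in\Lambda_n}\IZ G\otimes_{\IZ G_\lambda}\IZ$. Apply
\eqref{equ:additivity} to the skeletal filtration.
\end{proof}

\begin{example}\label{exa:trees}
Let $G$ and $H$ be of type (FP). The action of $G\times\IZ$ on the line gives $o(G\times\IZ)=0$. In
particular $o(\IZ^k)=0$ for $k\ge1$. The action of $G*H$ on its Bass--Serre tree shows that $G*H$ is
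of type (FP), and that $o(G*H)$ is the sum of the images of $o(G)$ and $o(H)$ minus $[\IZ(G*H)]$.
\end{example}

A model for $\uE G$ is a $G$-$CW$-complex with finite isotropy groups in which every finite subgroup
has contractible fixed set. Let $U$ be the free abelian group on the isomorphism classes
$[H]$ of finite groups.

\begin{definition}[Universal Euler characteristic]
If $G$ has a finite model for $\uE G$, we put
\[
\chi_u(G):=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}[G_\lambda]\in U.
\]
\end{definition}

This does not depend on the model. Indeed, the same sum with conjugacy classes in place of
isomorphism classes is the functorial Euler characteristic of the proper orbit category of $G$, by
\cite[Example~5.3]{FLS2} applied to $G/H\mapsto(\uE G)^H$. For torsion-free $G$ we have
$\chi_u(G)=\chi(BG)\cdot[1]$. The homomorphism $[H]\mapsto1/|H|$ takes $\chi_u(G)$ to the $L^2$-Euler
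characteristic $\chi^{(2)}(G)$, see L\"uck \cite[Theorem~6.80]{Lueck02}.

\begin{lemma}[Cellular formula for the universal Euler characteristic]\label{lem:proper}
Let $Y$ be a finite $G$-$CW$-complex such that $Y^H$ is contractible for every finite subgroup
$H\subseteq G$. If every $G_\lambda$ has a finite model for $\uE G_\lambda$, then $G$ has a finite model
for $\uE G$, and
\[
\chi_u(G)=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}\chi_u(G_\lambda).
\]
In particular, an HNN extension $B\ast_C$ of groups with finite models has a finite model, and
$\chi_u(B\ast_C)=\chi_u(B)-\chi_u(C)$.
\end{lemma}
\begin{proof}
We recall the argument of L\"uck--Weiermann \cite[Proposition~5.1]{LW}. The space $Y\times\uE G$
is a model for $\uE G$. We obtain $Y_n\times\uE G$ from $Y_{n-1}\times\uE G$ by attaching the spaces
$(G\times_{G_\lambda}\uE G)\times D^n$ along $(G\times_{G_\lambda}\uE G)\times S^{n-1}$. As a
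$G_\lambda$-space, $\uE G$ is homotopy equivalent to a finite model for $\uE G_\lambda$. Substitute these
finite models, inductively over $n$, and make the attaching maps cellular. This does not change the
$G$-homotopy type. The result has one cell $G/H\times D^{n+m}$ for each $\lambda\in\Lambda_n$ and each
cell $G_\lambda/H\times D^m$ of the finite model for $\uE G_\lambda$. For the last assertion let $Y$ be the
Bass--Serre tree.
\end{proof}

\section{Right-Angled Artin Groups and Their Coset Posets}\label{sec:construction}

Let $L$ be a flag simplicial complex, possibly infinite. The \emph{right-angled Artin group} $A_L$
has a generator $a_v$ for each vertex $v$ and a relation $a_va_w=a_wa_v$ for each edge $\{v,w\}$. It
is torsion-free. For a full subcomplex $K\subseteq L$, the group $A_K$ is a retract of $A_L$. In
particular, each $k$-simplex $\sigma$ gives a subgroup $A_\sigma\cong\IZ^{k+1}$. We put
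$A_\emptyset=\{1\}$.

We call a simplicial action of a group $T$ on $L$ \emph{admissible} if no edge joins two vertices of
the same orbit. The stabilizer $T_\sigma$ of a simplex then fixes it pointwise. The barycentric
subdivision of a simplicial $T$-complex is always a flag complex with an admissible action.

\begin{construction}[The groups $G(L,\psi)$]\label{con:group}
Let $T$ act admissibly on a non-empty flag complex $L$, and let $\psi\colon T\to\IZ$ be a homomorphism.
The group $T$ acts on $A_L$ by permuting the generators. Put
\[
\Gamma:=A_L\rtimes T.
\]
There is a homomorphism $\phi\colon\Gamma\to\IZ$ with $\phi(a_v)=1$ for all vertices $v$ and
$\phi|_T=\psi$. We define
\[
G(L,\psi):=\ker(\phi).
\]
\end{construction}

Let $\calp_L$ be the set of cosets $aA_\sigma$, where $a\in A_L$ and $\sigma$ is a simplex of $L$ or
empty, ordered by inclusion. The group $\Gamma$ acts on it by
$(b,t)\cdot aA_\sigma=b\,t(a)A_{t\sigma}$. Let $\calp_L^+$ be the invariant subposet of cosets with
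$\sigma\ne\emptyset$. We denote the geometric realizations of these posets by $Y_L$ and $Y_L^+$.

For finite $L$, the space $Y_L$ is the standard realization of the right-angled building of $A_L$.
Its intervals are the cubes of a finite-dimensional CAT(0) cube complex, see Charney--Davis
\cite{CD} and Davis \cite{Davis98}. This is the only geometric input.

\begin{lemma}[Contractibility of fixed sets]\label{lem:contractible}
For every finite subgroup $H\subseteq\Gamma$, the space $Y_L^H$ is contractible. In particular $Y_L$ is
contractible.
\end{lemma}
\begin{proof}
Let $\overline H$ be the image of $H$ in $T$. The finite $\overline H$-invariant full subcomplexes
$K\subseteq L$ with $H\subseteq A_K\rtimes\overline H$ form a directed system with union $L$. For each of
them $H$ acts by isometries on the complete CAT(0) space $Y_K$. So $Y_K^H$ is non-empty and convex
\cite[Corollary~II.2.8]{BH}, and hence contractible. The complex $Y_L^H$ is the directed union of the
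subcomplexes $Y_K^H$.
\end{proof}

The elements of $\calp_L$ outside $\calp_L^+$ are the singletons $\{a\}$. They are minimal and form
one orbit $\Gamma/T$. The elements above $\{a\}$ are the cosets $aA_\sigma$ with $\sigma\neq\emptyset$, and
they form a copy of the poset of simplices of $L$. Thus we have a pushout of $\Gamma$-spaces
\begin{equation}\label{equ:pushout}
\begin{CD}
\Gamma\times_TL @>>> Y_L^+\\
@VVV @VVV\\
\Gamma\times_T\cone(L) @>>> Y_L
\end{CD}
\end{equation}
whose vertical maps are inclusions of subcomplexes. The next lemma says that $Y_L^+$ remains finite
when we restrict the action to the infinite index subgroup $G(L,\psi)$, whatever $\psi$ is.

\begin{lemma}[Equivariant cells of $Y_L^+$]\label{lem:cells}
Suppose that $T$ acts on $L$ with finite stabilizers and finitely many orbits of simplices. Put
$G=G(L,\psi)$. Then $Y_L^+$ is a finite $G$-$CW$-complex. It has one equivariant $n$-cell for each
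$T$-orbit of chains $\sigma_0\subsetneq\dots\subsetneq\sigma_n$ of simplices of $L$, with isotropy group
isomorphic to $\IZ^{\dim\sigma_0}\times T_{\sigma_n}$.
\end{lemma}
\begin{proof}
Every $n$-simplex of $Y_L^+$ has the form $aA_{\sigma_0}\subsetneq\dots\subsetneq aA_{\sigma_n}$, where $a$
is any element of the smallest coset. So the $\Gamma$-orbits of simplices correspond to the $T$-orbits of
chains. An element $(b,t)$ stabilizes $A_\sigma$ if and only if $t\sigma=\sigma$ and $b\in A_\sigma$. By
admissibility, the stabilizer of the simplex with $a=1$ is therefore $S=A_{\sigma_0}\times T_{\sigma_n}$.

Since $\sigma_0$ is non-empty, $\phi(S)=\IZ$. Hence $GS=\Gamma$, and $\Gamma/S$ is the single $G$-orbit
$G/(G\cap S)$. As $\psi$ vanishes on the finite group $T_{\sigma_n}$, we have
$G\cap S=\ker(\phi|_{A_{\sigma_0}})\times T_{\sigma_n}$.
\end{proof}

\section{Homotopy Pushout Formula for the Groups $G(L,\psi)$}\label{sec:formula}

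We now take $\psi$ to be surjective. The cone points in \eqref{equ:pushout} then also form a single
orbit under $G(L,\psi)$. We write $\Lk(v)$ for the link of a vertex $v$.

\begin{theorem}[Homotopy Pushout Formula]\label{the:formula}
Let $T$ act freely and admissibly on a non-empty flag complex $L$, with finitely many orbits of
simplices. Let $\psi\colon T\to\IZ$ be surjective with kernel $\pi$. Put $G=G(L,\psi)$, let
$i\colon\pi\to G$ be the inclusion, and let $V$ be a set of representatives for the $T$-orbits of vertices.
Regard $C_*(L)$ as a $\IZ\pi$-chain complex. Then:
\begin{enumerate}
\item\label{the:formula:pushout} The space $BG$ is the homotopy pushout of a diagram
$B\pi\leftarrow\pi\backslash L\to F$ in which $F$ is homotopy equivalent to a finite complex;
\item\label{the:formula:fp} If $L$ is simply connected, then $G$ is finitely presented;
\item\label{the:formula:o} If $\pi$ and $C_*(L)$ are of type (FP), then $G$ is of type (FP) and
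\[
o(G)=i_*\bigl(o(\pi)-o(C_*(L))\bigr)+\sum_{v\in V}\bigl(1-\chi(\Lk(v))\bigr)\cdot[\IZ G];
\]
\item\label{the:formula:cd} If in addition $C_*(L)$ has length at most $d$, then
\[
\cd(G)\le\max\{\cd(\pi),\,d+1,\,\dim L\}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\psi$ is surjective, $GT=\Gamma$. Also $G\cap T=\pi$. So \eqref{equ:pushout}, restricted to $G$,
is a pushout
\begin{equation}\label{equ:Gpushout}
\begin{CD}
G\times_\pi L @>>> Y_L^+\\
@VVV @VVV\\
G\times_\pi\cone(L) @>>> Y_L.
\end{CD}
\end{equation}

\noindent\ref{the:formula:pushout} Apply $EG\times_G-$ to \eqref{equ:Gpushout}. The left column becomes
$\pi\backslash L\to B\pi$ up to homotopy, and the lower right corner becomes $BG$ by
Lemma~\ref{lem:contractible}. By Lemma~\ref{lem:cells}, the space $F:=EG\times_GY_L^+$ is built from finitely
many pieces $B\IZ^k\times D^n$ attached along $B\IZ^k\times S^{n-1}$. Hence it is homotopy finite.

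\smallskip\noindent\ref{the:formula:fp} Attaching cones along simply connected complexes changes neither
the set of components nor the fundamental group. Thus $Y_L^+$ is simply connected, and $G\cong\pi_1(F)$.

\smallskip\noindent\ref{the:formula:o} and~\ref{the:formula:cd}. Put $D_*=C_*(\cone(L),L)$. From
\eqref{equ:Gpushout} we obtain an exact sequence
\begin{equation}\label{equ:sequence}
0\to C_*(Y_L^+)\to C_*(Y_L)\to\IZ G\otimes_{\IZ\pi}D_*\to0,
\end{equation}
whose middle term is quasi-isomorphic to $\IZ$.

The complex $D_*$ is quasi-isomorphic to the mapping cone of the augmentation $C_*(L)\to\IZ$. This
mapping cone contains $\IZ$ as a subcomplex with quotient $\Sigma C_*(L)$. Hence $D_*$ is of type (FP) over
$\IZ\pi$, its length is at most $\max\{\cd(\pi),d+1\}$, and
\[
o(D_*)=o(\pi)-o(C_*(L)).
\]

By Lemmas~\ref{lem:cellular} and~\ref{lem:cells}, the complex $C_*(Y_L^+)$ is of type (FP). Its length is
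at most $\dim L$, because a chain $\sigma_0\subsetneq\dots\subsetneq\sigma_n$ satisfies
$n+\dim\sigma_0\le\dim L$. Chains with $\dim\sigma_0\ge1$ contribute nothing to the obstruction, by
Example~\ref{exa:trees}. Each remaining orbit of chains has a unique representative with $\sigma_0=v\in V$,
and it contributes $(-1)^n[\IZ G]$. For fixed $v$ there is one such chain with $n=0$, and those with
$n\ge1$ correspond to the $(n-1)$-simplices of the barycentric subdivision of $\Lk(v)$. Therefore
\[
o(C_*(Y_L^+))=\sum_{v\in V}\bigl(1-\chi(\Lk(v))\bigr)\cdot[\IZ G].
\]
Both assertions follow by applying \eqref{equ:additivity} to \eqref{equ:sequence}.
\end{proof}

\begin{example}[Infinite cyclic coverings]\label{exa:cyclic}
Let $T=\IZ$ and $\psi=\id$, so that $L$ is an infinite cyclic covering of a finite complex. If the
integral homology of $L$ is finitely generated, then $G(L,\id)$ is of type (FF), with Euler characteristic
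\[
1-\chi(L)+\sum_{v\in V}\bigl(1-\chi(\Lk(v))\bigr).
\]
If $L$ is a line with two orbits of vertices, this number is $-2$. We can check it directly. In this case
$Y_L^+$ is a tree, and the quotient graph of groups is a square with trivial edge groups and vertex groups
$1,\IZ,1,\IZ$. So $G(L,\id)$ is free of rank three.
\end{example}

\section{Realization of Finiteness Obstructions}\label{sec:realization}

\subsection{The Realization Theorem}

It remains to find complexes $L$ with prescribed obstruction. The following lemma combines Wall's
realization of projective modules \cite{Wall65} with Mather's trick \cite{Mather}.

\begin{lemma}[Periodic complexes with prescribed obstruction]\label{lem:L}
Let $\pi$ be a finitely generated group and $P$ a finitely generated projective $\IZ\pi$-module. Then
$T=\pi\times\IZ$ acts freely and admissibly, with finitely many orbits of simplices, on a connected flag
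complex $L$ of dimension at most $3$ with the following properties.
\begin{enumerate}
\item The $\IZ\pi$-chain complex $C_*(L)$ is of type (FP) and has length at most $2$, and
$o(C_*(L))=[P]$ in $\Kr(\IZ\pi)$.
\item If $\pi$ is finitely presented, then $L$ is simply connected.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\pi$ is finitely presented, let $\Theta$ be the Cayley $2$-complex of a finite presentation. Otherwise let
$\Theta$ be the Cayley graph of a finite generating set. Choose a decomposition $\IZ\pi^r=P\oplus P'$, and
let $t$ generate the second factor of $T$. Then
\[
\IZ T^r=P[t,t^{-1}]\oplus P'[t,t^{-1}].
\]
Let $\alpha$ be the $\IZ T$-endomorphism $(1-t)\oplus\id$ of this module. It is injective, and its cokernel
is isomorphic to $P$ as a $\IZ\pi$-module.

The product $\Theta\times\IR$ is a connected finite free $T$-$CW$-complex. Attach $r$ free orbits of
$2$-spheres at vertices. The new cells span a summand $\IZ T^r$ of the second cellular chain module. Since
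the $1$-skeleton is connected, each element of this summand is the image of the fundamental class under
a map from $S^2$ to the $2$-skeleton. So we can attach $r$ free orbits of $3$-cells with cellular
differential $\alpha$. The resulting finite free $T$-$CW$-complex $Z$ has dimension at most $3$, it is simply
connected if $\Theta$ is, and
\[
C_*(Z)=C_*(\Theta\times\IR)\oplus\bigl(\IZ T^r\xrightarrow{\ \alpha\ }\IZ T^r\bigr),
\]
with the second summand in degrees $3$ and $2$. Over $\IZ\pi$ this complex is quasi-isomorphic to
$C_*(\Theta)\oplus\Sigma^2P$, and $C_*(\Theta)$ is a finite free complex of length at most $2$.

The finite complex $T\backslash Z$ is homotopy equivalent to a finite simplicial complex of the same
dimension \cite[Theorem~2C.5]{Hatcher}. Let $L$ be the barycentric subdivision of the corresponding
$T$-covering. It is $T$-homotopy equivalent to $Z$ and has all the required properties.
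\end{proof}

\begin{theorem}[Realization Theorem]\label{the:realization}
Let $\pi$ be a group of type (FP) and let $x\in K_0(\IZ\pi)$. Then there are a group $G$ and homomorphisms
$i\colon\pi\to G$ and $\rho\colon G\to\pi$ with $\rho\circ i=\id_\pi$ such that:
\begin{enumerate}
\item The group $G$ is of type (FP) and $o(G)=i_*(x)$;
\item We have $\cd(G)\le\max\{\cd(\pi),3\}$;
\item If $\pi$ is finitely presented, then so is $G$, and $BG$ is finitely dominated.
\end{enumerate}
In particular, $G$ is of type (FF) if and only if $x$ vanishes in $\Kr(\IZ\pi)$.
\end{theorem}
\begin{proof}
Every element of $\Kr(\IZ\pi)$ is the class of a finitely generated projective module. Choose $P$ with
$[P]=o(\pi)-x$ in $\Kr(\IZ\pi)$, and take $T=\pi\times\IZ$ and $L$ from Lemma~\ref{lem:L}. Let
$\psi\colon T\to\IZ$ be the projection and put $G_0=G(L,\psi)$. The composite
$A_L\rtimes T\to T\to\pi$ restricts to a retraction of $G_0$ onto $\pi$.

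By Theorem~\ref{the:formula}, the group $G_0$ is of type (FP), satisfies
$\cd(G_0)\le\max\{\cd(\pi),3\}$, is finitely presented if $\pi$ is, and has
\[
o(G_0)=i_*(x)+m\cdot[\IZ G_0]
\]
for some $m\in\IZ$. We remove the last term using Example~\ref{exa:trees}. A free product with $\IZ$
lowers $m$ by one. The direct product of free groups of ranks two and three has a finite $2$-dimensional
classifying space of Euler characteristic $2$, so a free product with this group raises $m$ by one. These
operations preserve the other properties, where we extend the retraction trivially over the new free
factors. After $|m|$ steps we obtain $G$.

The last assertion holds because $\rho_*\circ i_*$ is the identity of $\Kr(\IZ\pi)$.
\end{proof}

\subsection{Serre's Question and the Farrell--Jones Conjecture}

Groups of type (FP) are torsion-free. For a torsion-free group $\pi$, the $K$-theoretic Farrell--Jones
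Conjecture for $\IZ\pi$ in degrees at most zero is the statement
\begin{equation}\label{equ:FJ}
\Kr(\IZ\pi)=0\quad\text{and}\quad K_{-n}(\IZ\pi)=0\ \text{ for all }n\ge1,
\end{equation}
see \cite{BLR}. It is known for many groups, for example for torsion-free hyperbolic and
CAT(0) groups \cite{BL}.

\begin{theorem}[Serre's question and lower $K$-theory]\label{the:Serre}\
\begin{enumerate}
\item\label{the:Serre:FP} The following statements are equivalent.
\begin{itemize}
\item[(a)] Every group of type (FP) is of type (FF).
\item[(b)] We have $\Kr(\IZ\pi)=0$ for every group $\pi$ of type (FF).
\item[(c)] Every group $\pi$ of type (FP) satisfies \eqref{equ:FJ}.
\end{itemize}
\item\label{the:Serre:F} The following statements are equivalent.
\begin{itemize}
\item[(a)] Every finitely dominated aspherical $CW$-complex is homotopy equivalent to a finite one.
\item[(b)] We have $\Kr(\IZ\pi)=0$ for every group $\pi$ of type (F).
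\item[(c)] Every finitely presented group $\pi$ of type (FP) satisfies \eqref{equ:FJ}.
\end{itemize}
\item\label{the:Serre:dim} Let $d\ge3$. Every group of type (FP) and cohomological dimension at most $d$ is
of type (FF) if and only if $\Kr(\IZ\pi)=0$ for every such group $\pi$. The same holds within the class of
finitely presented groups.
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{the:Serre:FP} Assume (a), and let $\pi$ be of type (FF) and $x\in K_0(\IZ\pi)$. The group $G$ of
Theorem~\ref{the:realization} is of type (FF) by (a), so $x$ vanishes in $\Kr(\IZ\pi)$. This proves (b).

Assume (b), and let $\pi$ be of type (FP). For $n\ge1$ the group $\pi\times\IZ^n$ is of type (FF) by
Example~\ref{exa:trees}, so $\Kr(\IZ[\pi\times\IZ^n])=0$. The Fundamental Theorem of algebraic $K$-theory
\cite[Chapter~XII]{Bass} exhibits $K_0(\IZ\pi)\oplus K_{-n}(\IZ\pi)$ as a direct summand of
$K_0(\IZ[\pi\times\IZ^n])$, with the free modules in the first summand. This gives (c). Finally, (c) implies
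(a), since $o(\pi)$ then vanishes in $\Kr(\IZ\pi)$.

\smallskip\noindent\ref{the:Serre:F} Statement (a) says that every finitely presented group of type (FP) is
of type (FF). All groups in the proof of \ref{the:Serre:FP} are finitely presented if $\pi$ is, so the same
proof applies.

\smallskip\noindent\ref{the:Serre:dim} One implication is clear. The other follows from
Theorem~\ref{the:realization}, since $\cd(\pi)\le d$ implies $\cd(G)\le d$.
\end{proof}

For example, if all finitely presented groups of type (FP) and cohomological dimension at most three are of
type (F), then every finitely generated projective module over the integral group ring of a group with a
finite aspherical presentation is stably free.

\section{Comparison with Results of Bestvina--Brady, Leary, and Davis}\label{sec:comparison}

\subsection{Earlier Forms of the Construction}

For trivial $T$, the group $G(L,0)$ is the group of Bestvina--Brady \cite{BB}, who proved that for finite $L$
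it is of type (FP) if and only if $L$ is acyclic. The case of finite $T$ was studied by Leary--Nucinkis
\cite{LN}. Leary \cite{Leary02} used finite extensions of such groups to study finiteness obstructions over
the rationals. When $L$ is the universal covering of a finite flag complex with deck group $T$, the group
$G(L,0)$ is one of Leary's generalized Bestvina--Brady groups \cite{Leary18}. Finiteness properties of the
groups $A_L\rtimes T$ were investigated by Kropholler--Martino \cite{KM}. The use of the cosets of the abelian
subgroups $A_\sigma$ to study kernels of characters is due to Meier--Meinert--VanWyk \cite{MMV}.

What we add is the choice of a surjective $\psi$. For $\psi=0$ the cone points in \eqref{equ:pushout} fall into
infinitely many $G$-orbits, and any reduced homology of $L$ is repeated infinitely often. For surjective $\psi$
there is one orbit. Acyclicity of $L$ can then be relaxed to finite domination over $\ker(\psi)$, as in
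Example~\ref{exa:cyclic}, and this leaves room for a finiteness obstruction.

\subsection{Earlier Realization and Uniqueness Results}

Wall \cite{Wall65} realized every element of $\Kr(\IZ\pi)$, for finitely presented $\pi$, by a finitely
dominated complex with fundamental group $\pi$. His complexes carry the obstruction in their higher homotopy
groups. There are two classical ways of passing to aspherical spaces. One is the theorem of Kan--Thurston
\cite{KT}, with the refinement of Baumslag--Dyer--Heller \cite{BDH} for finite complexes. The other is the
reflection group trick of Davis \cite[Chapter~11]{Davis08}, which reduces several conjectures about groups of
type (F) to closed aspherical manifolds. Theorem~\ref{the:Serre} is modeled on such reductions. However, these
methods control finiteness by turning finite complexes into finite complexes, and for those the obstruction is
zero.

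For spaces, it is classical that additivity characterizes the Euler characteristic, see Watts \cite{Watts},
and L\"uck \cite{Lueck89} for the equivariant version. The universal invariant with values in $U$ was studied
for orbifolds by Gusein-Zade, Luengo, and Melle-Hern\'andez \cite{GLM}. These arguments take a space apart cell
by cell. They do not apply to groups, because the skeleta of $BG$ are in general neither aspherical nor
$\pi_1$-injective. In the next section we enlarge $G$ instead.

\section{Complexes of Groups and Uniqueness of Euler Characteristics}\label{sec:uniqueness}

Fix a non-empty class $\calf$ of finite groups which is closed under isomorphisms and subgroups. Let
$\calg_\calf$ be the class of groups $G$ which have a finite model for $\uE G$ and whose finite subgroups belong
to $\calf$. If $\calf$ contains only trivial groups, then $\calg_\calf$ is the class of groups of type (F).

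\begin{definition}[Additive invariant of groups]
An \emph{additive invariant} on $\calg_\calf$ is a function $\mu$ from the isomorphism classes in $\calg_\calf$ to
an abelian group such that
\[
\mu(B\ast_C)=\mu(B)-\mu(C)
\]
whenever $B,C\in\calg_\calf$ and $B\ast_C$ is the HNN extension defined by two injective homomorphisms
$C\to B$.
\end{definition}

The group $B\ast_C$ belongs to $\calg_\calf$ by Lemma~\ref{lem:proper}, since its finite subgroups are conjugate
into $B$. We assume nothing about amalgams, products, or subgroups of finite index.

We will compute $\mu(A_L\rtimes G)$ in two ways. The first uses the following splitting.

\begin{lemma}[Removing an orbit of vertices]\label{lem:splitting}
Let $T$ act admissibly on a flag complex $L$. Let $v$ be a vertex, and let $L'$ be the full subcomplex on the
vertices outside $Tv$. Then $A_L\rtimes T$ is the HNN extension of $A_{L'}\rtimes T$ whose stable letter
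centralizes the subgroup $A_{\Lk(v)}\rtimes T_v$.
\end{lemma}
\begin{proof}
The link of $v$ lies in $L'$ because the action is admissible, and it is a full subcomplex because $L$ is flag.
So $A_{\Lk(v)}\rtimes T_v$ is a subgroup of $A_{L'}\rtimes T$. Let $E$ be the HNN extension and $s$ its stable
letter. The inclusion of $A_{L'}\rtimes T$ and $s\mapsto a_v$ define a homomorphism $E\to A_L\rtimes T$.

In the other direction, use the identity on $A_{L'}\rtimes T$ and send $a_{tv}$ to $tst^{-1}$. This is well defined
since $s$ commutes with $T_v$, and it is compatible with conjugation by $T$. Every edge outside $L'$ has the form
$\{tv,tw\}$ with $w\in\Lk(v)$, and the corresponding relation holds in $E$ since $s$ commutes with $a_w$. The two
homomorphisms are mutually inverse on generators.
\end{proof}

\begin{theorem}[Uniqueness Theorem]\label{the:uniqueness}
Every function $\mu_0$ from the isomorphism classes in $\calf$ to an abelian group extends to exactly one additive
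invariant $\mu$ on $\calg_\calf$. In terms of the equivariant cells of a finite model for $\uE G$, it is given by
\begin{equation}\label{equ:unique}
\mu(G)=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}\mu_0(G_\lambda).
\end{equation}
In particular, every additive invariant of groups of type (F) satisfies $\mu(G)=\chi(BG)\cdot\mu(1)$.
\end{theorem}
\begin{proof}
The right-hand side of \eqref{equ:unique} is the image of $\chi_u(G)$ under the linear extension of $\mu_0$. So it
is well defined, extends $\mu_0$, and is additive by Lemma~\ref{lem:proper}. For uniqueness, let $\delta$ be an
additive invariant which vanishes on $\calf$. We prove $\delta=0$.

First let $H\in\calf$ act admissibly on a finite flag complex $K$. We claim that
\begin{equation}\label{equ:finite}
A_K\rtimes H\in\calg_\calf\quad\text{and}\quad\delta(A_K\rtimes H)=0.
\end{equation}
This holds if $K$ is empty. Otherwise Lemma~\ref{lem:splitting} writes $A_K\rtimes H$ as an HNN extension whose base
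group and associated subgroup have the same form, for complexes with fewer vertices. So the claim follows by
induction.

Now let $G\in\calg_\calf$. A finite $G$-$CW$-complex is $G$-homotopy equivalent to a simplicial $G$-complex with
finitely many orbits of simplices. This is proved as in \cite[Theorem~2C.5]{Hatcher}, applying simplicial
approximation inside the $H$-fixed set to the attaching map of each cell $G/H\times D^n$. After barycentric
subdivision we obtain a finite model $L$ for $\uE G$ which is a flag complex with an admissible action. Its vertex
links are finite, since the stabilizers are finite and there are finitely many orbits of simplices. We apply
Construction~\ref{con:group} with $T=G$ and $\psi=0$, and write $\Gamma=A_L\rtimes G$ and $N=\ker(\phi)$.

Add the orbits of vertices of $L$ one at a time. By Lemma~\ref{lem:splitting}, this builds $\Gamma$ from $G$ by
finitely many HNN extensions whose associated subgroups are of the form \eqref{equ:finite}. Hence
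$\Gamma\in\calg_\calf$ and
\begin{equation}\label{equ:first}
\delta(\Gamma)=\delta(G).
\end{equation}

Next we show that $N\in\calg_\calf$. Let $H\subseteq\Gamma$ be finite, and take $H$-fixed points in the pushout
\eqref{equ:pushout}. The left vertical map becomes the disjoint union, over the cosets $\gamma G$ fixed by $H$, of
the inclusions
\[
L^{\gamma^{-1}H\gamma}\longrightarrow\cone\bigl(L^{\gamma^{-1}H\gamma}\bigr).
\]
These are homotopy equivalences because $L$ is a model for $\uE G$. So $(Y_L^+)^H\to Y_L^H$ is a homotopy equivalence,
and $(Y_L^+)^H$ is contractible by Lemma~\ref{lem:contractible}. By Lemma~\ref{lem:cells}, the space $Y_L^+$ is a finite
$N$-$CW$-complex. Each of its isotropy groups is the product of some $\IZ^k$ with a finite group, and so has the finite
model $\IR^k$. Lemma~\ref{lem:proper} now provides a finite model for $\uE N$. The finite subgroups of $N$ belong to
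$\calf$ since $N\subseteq\Gamma$.

Finally, $\Gamma\cong N\rtimes\IZ$ is an HNN extension with base group $N$ and associated subgroup $N$. Therefore
$\delta(\Gamma)=\delta(N)-\delta(N)=0$. Together with \eqref{equ:first} this gives $\delta(G)=0$.
\end{proof}

The first consequence is that the formula for HNN extensions implies the formula for the complex of groups associated
to an action in any dimension.

\begin{corollary}[Homotopy Colimit Formula for additive invariants]
Let $\mu$ be an additive invariant on $\calg_\calf$. Let $Y$ be a finite $G$-$CW$-complex with isotropy groups in
$\calg_\calf$ such that $Y^H$ is contractible for all finite $H\subseteq G$. Then $G\in\calg_\calf$ and
\[
\mu(G)=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}\mu(G_\lambda).
\]
\end{corollary}
\begin{proof}
Every finite subgroup of $G$ fixes a point of $Y$ and so belongs to $\calf$. By Theorem~\ref{the:uniqueness}, $\mu$ is the
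composite of $\chi_u$ with a homomorphism. Now apply Lemma~\ref{lem:proper}.
\end{proof}

We also obtain axioms for the $L^2$-Euler characteristic and for Wall's rational Euler characteristic \cite{Wall61}. The
latter is defined for a group $G$ with a finite index subgroup $G'$ of type (F) as $\chi(BG')/[G:G']$.

\begin{corollary}[Axioms for Euler characteristics]
Consider the conditions $\mu(1)=1$ and $\mu(G')=[G:G']\cdot\mu(G)$ for subgroups $G'\subseteq G$ of finite index.
\begin{enumerate}
\item On groups with a finite model for $\uE G$, the $L^2$-Euler characteristic is the only real-valued additive invariant
satisfying these conditions.
\item On groups which are virtually of type (F), Wall's Euler characteristic is the only real-valued isomorphism
invariant which satisfies these conditions and is additive on groups of type (F).
\end{enumerate}
\end{corollary}
\begin{proof}
Both invariants have the stated properties. In (i) the conditions force $\mu(H)=1/|H|$ for finite $H$, so $\mu$ is
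determined by Theorem~\ref{the:uniqueness}. In (ii) the theorem determines $\mu$ on groups of type (F), and the index
condition determines it on the others.
\end{proof}

Without the index condition, $L^2$-Euler characteristics still account for all rational invariants. Let $\inj(H,G)$ be the
set of injective homomorphisms $H\to G$, on which $G$ acts by conjugation, and let $C_G(f)$ be the centralizer of the image
of $f$.

\begin{corollary}[Classification of rational additive invariants]
Let $\mu$ be a $\IQ$-valued additive invariant on the groups with a finite model for $\uE G$. Then there are unique rational
numbers $c_H$, indexed by the isomorphism classes of finite groups, such that for all these $G$
\[
\mu(G)=\sum_{[H]}c_H\cdot\sum_{[f]\in G\backslash\inj(H,G)}\chi^{(2)}\bigl(C_G(f)\bigr).
\]
For each $G$ only finitely many terms occur.
\end{corollary}
\begin{proof}
Let $K\subseteq G$ be finite. The $G$-set of pairs consisting of $f\in\inj(H,G)$ and a point of $(G/K)^{f(H)}$ has the two
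descriptions
\[
G\times_K\inj(H,K)\;\cong\coprod_{[f]\in G\backslash\inj(H,G)}G\times_{C_G(f)}(G/K)^{f(H)}.
\]
The left one shows that it has finitely many orbits, and that the reciprocals of the orders of their stabilizers add up to
$m_H(K):=|\inj(H,K)|/|K|$. Apply this to the cells of a finite model for $\uE G$. We see that there are finitely many classes
$[f]$, that $(\uE G)^{f(H)}$ is a finite model for $\uE C_G(f)$, and that
\[
\sum_{[f]}\chi^{(2)}\bigl(C_G(f)\bigr)=\sum_{n\ge0}(-1)^n\cdot\sum_{\lambda\in\Lambda_n}m_H(G_\lambda).
\]
The sum on the left is empty unless $H$ embeds in some $G_\lambda$.

We have $m_K(K)\ne0$, and $m_H(K)=0$ unless $H\cong K$ or $|H|<|K|$. By induction on the order there are unique numbers $c_H$
with $\mu(K)=\sum_{[H]}c_H\,m_H(K)$ for all finite groups $K$. Substituting this in \eqref{equ:unique} proves the formula.
\end{proof}

\end{document}
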